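# CENTRAL LIMIT THEOREMS FOR NONLOCAL FUNCTIONALS OF GAUSSIAN FIELDS

Claude

*Autonomous unpublished manuscript*

We prove limit theorems for functionals of a stationary Gaussian field whose Malliavin derivative is asymptotically stationary, and we show that all Betti numbers of excursion sets are of this type. As applications, we obtain variance asymptotics and a central limit theorem for the number of excursion components of monochromatic random waves, and a central limit theorem for the number of nodal domains of fields with a bounded spectral density.

**1. Introduction.** This paper establishes central limit theorems (CLTs) for functionals of a stationary Gaussian field $f$ on $\mathbb R^d$ that are not integrals of local quantities, and whose Wiener chaos expansion is infinite and not explicit. We show that it is enough for the Malliavin derivative of the functional to be asymptotically stationary in a weak sense. We then prove that every Betti number of the excursion set $\{f\ge \ell\}\cap[-R,R]^d$ has this property, at every level $\ell$, with no assumption on the decay of correlations or of connection probabilities.

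Two consequences are as follows. For the monochromatic random wave, the number of components of the excursion set has variance $(c(\ell)+o(1))R^{d+1}$, and it satisfies a CLT whenever $c(\ell)>0$. In the plane, $c(\ell)>0$ for all $\ell<0$ and all $\ell>1$. For fields with a bounded spectral density, under mild regularity conditions, the number of nodal domains has variance of exact order $R^d$ and satisfies a CLT.

Inside one Wiener chaos, Nualart and Peccati (2005) reduced the CLT to the vanishing of contractions. To use their theorem on an infinite expansion, one must estimate the contractions and control the tail of the series. For local functionals, both tasks rely on explicit Hermite expansions [see Breuer and Major (1983), Dobrushin and Major (1979) and Maini and Nourdin (2024)]. This is how the second chaos was found to govern the Euler characteristic of excursion sets of random waves [see Cammarota and Marinucci (2018)]. For a nonlocal functional, one usually approximates the functional itself by local ones, which requires quantitative information on long-range connections. We approximate its derivative instead. By a Fourier restriction inequality, an error in the derivative costs only its local $L^2$ norm. A convergence without any rate is therefore sufficient, and for Betti numbers such a convergence follows from monotonicity.

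Our motivation comes from the study of nodal domains, for which Bogomolny and Schmit (2002) predicted the mean and the variance. Nazarov and Sodin (2009, 2016) proved concentration and a law of large numbers, and later a polynomial lower bound for the variance [Nazarov and Sodin (2020)]. For the component count of monochromatic waves, Beliaev, McAuley and Muirhead (2022, 2025) obtained a lower bound of order $R^3$ in the plane, for a range of nonzero levels, and an upper bound of order $R^{(3d+1)/2}$. To our knowledge, neither the order of this variance nor a limit law was known. CLTs have been proved for moving averages with rapidly decaying kernels [Beliaev, McAuley and Muirhead (2024), Hirsch and Lachièze-Rey (2024)]. McAuley and Muirhead (2025) treated the Gaussian free field at noncritical levels by a chaos expansion. From Beliaev, Muirhead and Rivera (2020) and from the papers just quoted, we borrow the idea of expressing derivatives of topological quantities through pivotal critical points.

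One case is not settled here. For monochromatic waves at level zero we prove only that the variance is $o(R^{d+1})$, so the Bogomolny–Schmit prediction remains open.

**2. The main result.** Fix $d\ge2$ and a symmetric probability measure $\rho$ on $\mathbb R^d$ with finite moments of all orders. Let $H$ be the real Hilbert space of those $\phi\in L^2(\rho;\mathbb C)$ such that $\phi(-\xi)=\overline{\phi(\xi)}$, and let $X$ be an isonormal Gaussian process on $H$. We set
$$e_x(\xi)=e^{ix\cdot\xi},\qquad f(x)=X(e_x),\qquad K(x)=\mathbb E[f(0)f(x)].$$
The field $f$ has a $C^\infty$ version, and the suprema of its derivatives on compact sets have moments of all orders.

We write $I_q$ for the multiple integral of order $q$, $\Pi_q$ for the projection on the $q$th chaos, $D$ for the Malliavin derivative and $\delta$ for its adjoint [see Nualart (2006)]. For $0<t<1$, the operator $P_t=\sum_q t^q\Pi_q$ is given by Mehler's formula
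$$P_t\Psi(g)=\mathbb E[\Psi(tg+sZ)],\qquad s=\sqrt{1-t^2},$$
where $Z$ is an independent copy of $f$. Constants $C,c>0$ never depend on $R$ or $t$.

For $R\ge1$, put $\Lambda_R=[-R,R]^d$ and
$$w(R)=R^d\sup_{\xi\in\mathbb R^d}(1+|\xi|)^{d+1}\rho(B(\xi,1/R)).\tag{1}$$
For a complex measure $\nu$, let $\|\nu\|_*^2=\sum_{z\in\mathbb Z^d}|\nu|(Q_z)^2$, where $Q_z=z+[0,1)^d$. By a *stationary field* we mean a field $m(x)=M(f(x+\cdot))$ with $\mathbb E[M(f)^2]<\infty$.

A family $\{F_R:R\ge1\}$ of integrable functionals of $f$ is called *admissible* if, for all $R$ and $t$, we have $P_tF_R\in L^2$ and
$$DP_tF_R=t\int e_x\,\nu_{t,R}(dx),\tag{2}$$
where the $\nu_{t,R}$ are random signed measures on $\Lambda_R$ with the following two properties:

(A1) for some $\theta<1$, $\mathbb E\|\nu_{t,R}\|_*^2\le CR^d(1-t)^{-\theta}$;

(A2) for some stationary field $m$, $\mathbb E\|\nu_{1/2,R}-m\mathbf 1_{\Lambda_R}dx\|_*^2=o(R^d)$.

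We then set $m_q=2^q\Pi_qm$ and $a=m_0=\mathbb E[m(0)]$. One has $m_q(x)=I_q(U_x\phi_q)$, where $\phi_q\in H^{\odot q}$ and $U_x$ is multiplication by $e^{ix\cdot(\xi_1+\dots+\xi_q)}$. The spectral measure $\Sigma_q$ of $m_q$ is the image of $q!|\phi_q|^2\rho^{\otimes q}$ under $\xi_1+\dots+\xi_q$. In particular, $\Sigma_0=a^2\delta_0$, and $\Sigma_q$ is absolutely continuous with respect to $\rho^{*q}$.

THEOREM 1. *Let $\{F_R\}$ be admissible.*

(i) *We have $\operatorname{Var}(F_R)\le CR^dw(R)$.*

(ii) *Suppose that $\rho$ has a density $\gamma$, continuous at the origin, with $\gamma(\xi)\le C(1+|\xi|)^{-d-1}$. Then*
$$\lim_{R\to\infty}\frac{\operatorname{Var}(F_R)}{|\Lambda_R|}=v^2:=(2\pi)^d\sum_{q\ge0}\frac1{q+1}\int\gamma\,d\Sigma_q<\infty,\tag{3}$$
*and $|\Lambda_R|^{-1/2}(F_R-\mathbb EF_R)$ converges in distribution to $N(0,v^2)$.*

(iii) *Suppose that $w(R)\to\infty$ and that $\rho*\rho$ is absolutely continuous. Then, in $L^2$,*
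$$F_R-\mathbb EF_R=a\int_{\Lambda_R}f\,dx+\frac12\int_{\Lambda_R}\big(fm_1-\mathbb E[fm_1]\big)\,dx+o\big(\sqrt{R^dw(R)}\big).\tag{4}$$
*If $\rho$ is absolutely continuous, the second integral can be omitted.*

Our second theorem provides the examples. We assume:

(ND) for $x\neq y$, the vector $(f(x),\nabla f(x),f(y),\nabla f(y))$ is nondegenerate.

Let $B_{k,R}(\ell)$ be the $k$th Betti number of $\{f\ge\ell\}\cap\Lambda_R$, with coefficients in a fixed field. Thus $B_{0,R}(\ell)$ is the number of connected components of this set.

THEOREM 2. *Under* (ND), *for every $0\le k\le d-1$ and every $\ell\in\mathbb R$, the family $\{B_{k,R}(\ell)\}$ is admissible. The associated constants $a=a_k(\ell)$ satisfy*
$$\lim_{R\to\infty}\frac{\mathbb E[B_{k,R}(\ell)]}{|\Lambda_R|}=\int_\ell^\infty a_k(u)\,du.\tag{5}$$

REMARK 1. By (5), $-a_k$ is almost everywhere the derivative of the mean Betti number per unit volume. An explicit expression, valid at every level, is given in (17) below.

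2.1. *A restriction inequality.* When $\rho$ is the uniform measure on a sphere, the next lemma is a form of the trace inequality of Agmon and Hörmander (1976).

LEMMA 3. *For every complex measure $\nu$ carried by $\Lambda_R$ and every $r\ge1$,*
$$\int|\hat\nu|^2\,d\rho^{*r}\le Cw(R)\|\nu\|_*^2.\tag{6}$$

PROOF. A translation of $\hat\nu$ does not change $|\nu|$, so it suffices to treat $r=1$. Multiplying $\nu$ by $\chi(\cdot/R)$, where $\chi\in C_c^\infty$ equals 1 on $\Lambda_1$, we get $\hat\nu=\hat\nu*\psi_R$. Here $\psi_R=R^d\psi(R\,\cdot)$ for a fixed Schwartz function $\psi$. Hence $|\hat\nu|^2\le C|\hat\nu|^2*|\psi_R|$.

Given $\eta$, cover $\mathbb R^d$ by the balls of radius $1/R$ centered at the points $\eta+z/(R\sqrt d)$, $z\in\mathbb Z^d$. On the ball with index $z$ we have $|\psi_R(\cdot-\eta)|\le CR^d(1+|z|)^{-2d-2}$. By (1), the $\rho$-measure of this ball is at most
$$R^{-d}w(R)(1+|z|)^{d+1}(1+|\eta|)^{-d-1}.$$
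Summing over $z$ gives
$$\int|\hat\nu|^2d\rho\le Cw(R)\int\frac{|\hat\nu(\eta)|^2\,d\eta}{(1+|\eta|^2)^{(d+1)/2}}=C'w(R)\iint e^{-|x-y|}\nu(dx)\bar\nu(dy).$$
The last integral is at most $C\|\nu\|_*^2$. □

For $\Psi\in H^{\otimes q}$ and $1\le r\le q-1$, let $\|\Psi\|_{(r)}$ be the norm of $\Psi$ as an operator from $H^{\otimes r}$ to $H^{\otimes(q-r)}$. Then $\|\Psi\|_{(r)}\le\|\Psi\|$. If $\Psi$ is symmetric, its contraction of order $r$ is the kernel of the product of this operator with its adjoint, so that
$$\|\Psi\otimes_r\Psi\|\le\|\Psi\|_{(r)}\|\Psi\|.\tag{7}$$

LEMMA 4. *If $\Psi=\int_{\Lambda_R}e_{x+y_1}\otimes\dots\otimes e_{x+y_q}\,dx$, then $\|\Psi\|_{(r)}\le Cw(R)$.*

PROOF. Define $A:L^2(\Lambda_R)\to H^{\otimes r}$ by $A\psi=\int\psi(x)\,e_{x+y_1}\otimes\dots\otimes e_{x+y_r}\,dx$. By (6),
$$\|A\psi\|^2=\int|\hat\psi|^2d\rho^{*r}\le Cw(R)\|\psi\|_{L^2}^2.$$
Define $A'$ in the same way with $y_{r+1},\dots,y_q$. The operator associated with $\Psi$ is $A'A^*$. □

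2.2. *Proof of Theorem* 1. We shall use the following consequence of Nualart and Peccati (2005) and Peccati and Tudor (2005). If the kernels $\Psi_{q,R}\in H^{\odot q}$, $1\le q\le n$, have convergent norms, and all their contractions of orders $1,\dots,q-1$ tend to zero, then $(I_q(\Psi_{q,R}))_{q\le n}$ converges in distribution to a vector of independent centered Gaussian variables.

*The tail of the expansion.* The variable $F_{R,q}=t^{-q}\Pi_qP_tF_R$ does not depend on $t$. By (2), (6) and (A1),
$$\sum_{q\ge1}q\,t^{2q}\,\mathbb E[F_{R,q}^2]=\mathbb E\|DP_tF_R\|^2\le CR^dw(R)(1-t)^{-\theta}.$$
Take $t=1-1/(2n)$ and keep only the terms with $n\le q<2n$, for which $t^{2q}\ge1/16$. Summing over dyadic blocks, we obtain
$$\sum_{q\ge n}\mathbb E[F_{R,q}^2]\le Cn^{\theta-1}R^dw(R),\qquad n\ge1.\tag{8}$$
Since $P_tF_R\to F_R$ in $L^1$ as $t\to1$, it follows that $F_R\in L^2$ and $F_{R,q}=\Pi_qF_R$. This proves (i).

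*A single chaos.* Fix $q\ge1$ and put $u_{q,R}=\int_{\Lambda_R}e_x\,m_{q-1}(x)\,dx$. Projecting (2), with $t=1/2$, on the chaos of order $q-1$, and using (6) and (A2), we get
$$\mathbb E\|DF_{R,q}-u_{q,R}\|^2=o(R^dw(R)).$$
We have $\delta DF_{R,q}=qF_{R,q}$, and $\delta$ is bounded on the $H$-valued chaos of order $q-1$. Therefore
$$F_{R,q}=q^{-1}\delta(u_{q,R})+o\big(\sqrt{R^dw(R)}\big)\quad\text{in }L^2.\tag{9}$$
Let $\kappa_R=(2\pi)^{-d}|\Lambda_R|^{-1}|\hat{\mathbf 1}_{\Lambda_R}|^2$ be the Fejér kernel, which is a probability density. Then
$$\mathbb E\|u_{q,R}\|^2=(2\pi)^d|\Lambda_R|\int(\rho*\kappa_R)\,d\Sigma_{q-1}.\tag{10}$$
Applying (6) to the measures $e^{i\eta\cdot x}\mathbf 1_{\Lambda_R}dx$ shows that $\rho*\kappa_R\le Cw(R)$ everywhere. Consequently,
$$q\,\mathbb E[F_{R,q}^2]=\mathbb E\|DF_{R,q}\|^2=\mathbb E\|u_{q,R}\|^2+o(R^dw(R)).$$

*Proof of* (iii). Suppose that $\Sigma_{q-1}$ has a density $\varsigma$. As $\rho*\kappa_R$ has integral 1, for every $L>0$,
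$$\int(\rho*\kappa_R)\,d\Sigma_{q-1}\le L+Cw(R)\int_{\{\varsigma>L\}}\varsigma.$$
Since $w(R)\to\infty$, it follows that $\mathbb E[F_{R,q}^2]=o(R^dw(R))$. This applies to every $q\ge3$, and also to $q=2$ when $\rho$ is absolutely continuous. By (8), the sum of all these components is negligible. Formula (9), for $q=1$ and $q=2$, now gives (4).

*Proof of* (ii). Here $w$ is bounded. The functions $\gamma*\kappa_R$ are uniformly bounded, and converge to $\gamma$ in $L^1$ and at the origin. Since $\Sigma_q$ is absolutely continuous for $q\ge1$, we deduce (3) from (8) and (10).

For $q\ge2$ and $\phi\in H^{\otimes(q-1)}$, let $\Psi_R(\phi)$ be the symmetrization of $\int_{\Lambda_R}e_x\otimes U_x\phi\,dx$. Then $\delta(u_{q,R})=I_q(\Psi_R(\phi_{q-1}))$, and the computation leading to (10) gives
$$\|\Psi_R(\phi)\|\le CR^{d/2}\|\phi\|.$$
The linear combinations $\phi'$ of tensors $e_{y_2}\otimes\dots\otimes e_{y_q}$ are dense in $H^{\otimes(q-1)}$. For each of them, $\|\Psi_R(\phi')\|_{(r)}$ is bounded in $R$, by Lemma 4. Hence
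$$\limsup_{R\to\infty}R^{-d/2}\|\Psi_R(\phi_{q-1})\|_{(r)}\le C\inf_{\phi'}\|\phi_{q-1}-\phi'\|=0.$$
By (7), all contractions of $R^{-d/2}\Psi_R(\phi_{q-1})$ tend to zero. Thus $|\Lambda_R|^{-1/2}\sum_{q=1}^nF_{R,q}$ is asymptotically Gaussian for each $n$, and (8) allows us to let $n\to\infty$. □

2.3. *The derivative of a Betti number.* Fix $k$ and $R$. For a smooth function $g$, let $\beta(g,u)$ be the $k$th Betti number of $\{g\ge u\}\cap\Lambda_R$.

The cube $\Lambda_R$ is the disjoint union of its relatively open faces $S$, of dimensions $j=0,\dots,d$. A point $x\in S$ is *critical* if $\nabla_Sg(x)=0$. It is *nondegenerate* if, moreover, $\det\nabla_S^2g(x)\ne0$ and the $d-j$ other partial derivatives do not vanish at $x$. It is *simple* if, in addition, no other critical point has the same value. We call $g$ *generic* if all its critical points are simple, and we then denote their finite number by $n(g)$.

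By Morse theory on the cube [Goresky and MacPherson (1988), Handron (2002)], the homotopy type of $\{g\ge u\}\cap\Lambda_R$ changes only at critical values. At most one cell is attached when $u$ decreases through the value of a simple critical point. For such a point $x$, we define
$$\sigma_R(x,g)=\beta(g,g(x)-\varepsilon)-\beta(g,g(x)+\varepsilon)\in\{-1,0,1\},$$
with $\varepsilon>0$ small. We set $\sigma_R=0$ at all other points. Three facts will be needed.

(T1) A simple critical point persists under $C^2$-small perturbations, remains simple, and keeps the same value of $\sigma_R$. Indeed, no new critical value appears near $g(x)$, and superlevel sets at noncritical levels keep their topology.

(T2) If $g$ and $g'$ are generic, then
$$\int|\beta(g,u)-\beta(g',u)|\,du\le2\big(n(g)+n(g')\big)\|g-g'\|_{L^\infty(\Lambda_R)}.\tag{11}$$
To see this, recall that $\beta(g,\cdot)$ is the sum of the indicator functions of at most $n(g)$ persistence intervals. By the stability theorem of Cohen-Steiner, Edelsbrunner and Harer (2007), the intervals of $g$ and $g'$ can be partially matched so that matched endpoints differ by at most $\|g-g'\|_\infty$, while unmatched intervals have length at most $2\|g-g'\|_\infty$.

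(T3) Let $x$ be a nondegenerate critical point in the interior of a set $O\subset\mathbb R^d$, and let $\iota$ be the number of positive eigenvalues of $\nabla^2g(x)$. Call $x$ *positive in $O$* if $\iota=0$, or if a small $(\iota-1)$-sphere around $x$ in the positive eigenspace is a homological boundary in $\{g>g(x)\}\cap O$. For $\iota=1$, this means that its two points are joined by a path in that set. Put
$$\sigma_O(x,g)=\mathbf 1\{\iota=k,\ x\text{ is positive in }O\}-\mathbf 1\{\iota=k+1,\ x\text{ is not positive in }O\}.$$
The sphere is the boundary of the attached cell. Hence $\sigma_R=\sigma_{\Lambda_R}$ at simple interior critical points. Moreover, $\sigma_O$ is nondecreasing in $O$. Since chains have compact support, $\sigma_{x+\Lambda_r}(x,g)$ increases to $\sigma_{\mathbb R^d}(x,g)$ as $r\to\infty$. A similar monotonicity is used for point processes by Hiraoka, Shirai and Trinh (2018).

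Now let $Y=g+sZ$, with $g$ smooth and deterministic and $0<s\le1$. For $x\in S$, write
$$V(g)=(g(x),\nabla_Sg(x)),\qquad g^x=g-\mathbb E[f\mid V(f)=V(g)],$$
where the conditional expectation is the Gaussian regression. The field $Y$ conditioned on $V(Y)=(u,0)$ is
$$Y^{x,u}=g^x+sZ^x+uK(\cdot-x).$$
Let $p(x,u;g)$ be the density of $V(Y)$ at $(u,0)$.

We recall two facts about a smooth random map whose values have locally uniformly bounded densities. If it goes from dimension $j$ to dimension $j$, it almost surely has no degenerate zero. If it goes to dimension $j+1$, it almost surely has no zero [Azaïs and Wschebor (2009), Propositions 6.5 and 6.11]. Together with (ND), they imply that almost surely:

- $Y$ is generic, and a given level is not one of its critical values;
- $x$ is the only critical point of $Y^{x,u}$ with value $u$, and it is simple whenever $\det\nabla_S^2Y^{x,u}(x)\neq0$.

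The weighted Kac–Rice formula [Azaïs and Wschebor (2009), Theorems 6.2 and 6.4] reads
$$\mathbb E\sum_{x\text{ critical}}\omega(x,Y)=\iint p(x,u;g)\,\mathbb E\big[\omega(x,Y^{x,u})\,|\det\nabla_S^2Y^{x,u}(x)|\big]\,du\,dx.\tag{12}$$
In this subsection and the next, $dx$ on $\Lambda_R$ stands for the sum of the Lebesgue measures of the faces. Both sides of (12) define finite measures, so the formula extends from bounded continuous weights to bounded Borel weights. We denote the integrand by $\lambda(x,u;g)$ when $\omega=1$, and by $m_R(x,u;g)$ when $\omega=\sigma_R$. Thus $|m_R|\le\lambda$.

For a $j\times j$ matrix $A$, set
$$\mathcal M_s(A)=\sum_{|I|=|J|}s^{j-|I|}|\det A_{IJ}|,$$
where the sum runs over all minors and the empty minor equals 1. Expanding the minors of a sum, we see that $\mathcal M_s(A+sB)\le C(1+\|B\|)^j\mathcal M_s(A)$. Now $\nabla_S^2Y^{x,u}(x)=\nabla_S^2g(x)+sB$, where $B$ is the sum of $\nabla_S^2Z^x(x)$ and a fixed linear function of $(V(g)-(u,0))/s$. Absorbing the resulting polynomial factor in the Gaussian density, we get
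$$\lambda(x,u;g)\le Cs^{-j-1}\exp\big(-c|V(g)-(u,0)|^2/s^2\big)\,\mathcal M_s(\nabla_S^2g(x)).\tag{13}$$

PROPOSITION 5. *For all smooth $g$ and $h$,*
$$\frac d{d\varepsilon}\Big|_{\varepsilon=0}\mathbb E[\beta(g+\varepsilon h+sZ,\ell)]=\int h(x)\,m_R(x,\ell;g)\,dx.\tag{14}$$

PROOF. By (T1) and dominated convergence, $m_R(x,u;g+\varepsilon h)$ is continuous in $(u,\varepsilon)$ for each $x$. By (13), it is bounded for $|\varepsilon|\le1$. For generic $Y$ and noncritical $u$,
$$\beta(Y,u)=\sum_x\sigma_R(x,Y)\mathbf 1\{Y(x)\ge u\}.$$
Hence (12) gives
$$\mathbb E[\beta(Y,u)]=\int_u^\infty\!\!\int m_R(x,u';g)\,dx\,du',\tag{15}$$
which is continuous in $u$.

Let $\varphi$ be continuous with compact support, and put $\beta_\varphi(Y)=\int\varphi(u)\beta(Y,u)\,du$. If $Y$ is generic, then $\beta_\varphi(Y)=\sum_x\sigma_R(x,Y)\int_{-\infty}^{Y(x)}\varphi$. When $Y$ is replaced by $Y+\varepsilon h$, the critical value at $x$ moves by $\varepsilon h(x)+o(\varepsilon)$. By (T1), almost surely,
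$$\varepsilon^{-1}\big(\beta_\varphi(Y+\varepsilon h)-\beta_\varphi(Y)\big)\longrightarrow\sum_x\sigma_R(x,Y)\varphi(Y(x))h(x).$$
By (11), this quotient is bounded by a constant times $n(Y)+n(Y+\varepsilon h)$. The variable $n(Y+\varepsilon h)$ converges to $n(Y)$ almost surely. Its expectation also converges, by (12) and (13). The quotients are therefore uniformly integrable along any sequence $\varepsilon\to0$, and we may take expectations.

Applying this at every point of the segment from $g$ to $g+\varepsilon h$, we obtain
$$\mathbb E[\beta_\varphi(Y+\varepsilon h)]-\mathbb E[\beta_\varphi(Y)]=\int_0^\varepsilon\!\iint\varphi(u)h(x)\,m_R(x,u;g+\varepsilon'h)\,du\,dx\,d\varepsilon'.$$
Let $\varphi$ tend to the Dirac mass at $\ell$, and then differentiate at $\varepsilon=0$. Both steps are justified by the continuity properties noted above. □

The factor $s^{-j-1}$ in (13) is too singular to give (A1) directly. Most of it disappears after integration in $x$, by an argument of Yomdin (1987).

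LEMMA 6. *Let $Q$ be a unit cube of $\mathbb R^j$, $j\le d$, let $0<s\le 1$, and put $M=1+\|g\|_{C^{4d+2}(Q)}$. Then*
$$\int_Qe^{-c|\nabla g|^2/s^2}\mathcal M_s(\nabla^2g)\,dx\le Cs^j(M/s)^{1/4}.$$

PROOF. Let first $P$ be a polynomial of degree at most $4d+1$, and fix $I,J$ with $|I|=|J|$. Freeze the coordinates outside $J$. By Bézout's theorem, every point has at most $(4d)^{|I|}$ nondegenerate preimages under the map $x_J\mapsto(\partial_iP)_{i\in I}$. The area formula then gives
$$\int_Qe^{-c|\nabla P|^2/2s^2}|\det(\nabla^2P)_{IJ}|\,dx\le Cs^{|I|}.$$
Therefore $\int_Qe^{-c|\nabla P|^2/2s^2}\mathcal M_s(\nabla^2P)\,dx\le Cs^j$.

Now divide $Q$ into at most $C(M/s)^{1/4}$ cubes of side at most $(s/M)^{1/(4d)}$. On each of them, a Taylor polynomial $P$ of degree $4d+1$ satisfies $|\nabla(g-P)|+\|\nabla^2(g-P)\|\le Cs$. The integrand for $g$ is thus at most $Ce^{-c|\nabla P|^2/2s^2}\mathcal M_s(\nabla^2P)$ there. It remains to sum over the small cubes. □

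2.4. *Proof of Theorem* 2. Let $F_R=\beta(f,\ell)$ and $s=\sqrt{1-t^2}$. Since $\beta(Y,\ell)\le n(Y)$, formulae (12) and (13) show that $F_R$ is integrable, and that $P_tF_R$ is bounded by a polynomial in $\|f\|_{C^2(\Lambda_R)}$. Thus $P_tF_R\in L^2$ for all $t$, and so $P_tF_R=P_{\sqrt t}P_{\sqrt t}F_R$ lies in the domain of $D$.

For $\phi\in H$, the variable $\langle DP_tF_R,\phi\rangle$ is the derivative in probability of $P_tF_R$ in the direction of the function $x\mapsto\langle\phi,e_x\rangle$. By Proposition 5, formula (2) holds with
$$\nu_{t,R}(dx)=m_R(x,\ell;tf)\,dx.$$

We record an identity. Let $p_S(\ell)$ be the density of $V(f)$ at $(\ell,0)$, and write $K_x=K(\cdot-x)$. For nonnegative Borel functionals $\Psi$ and $\omega$,
$$\mathbb E\big[\Psi(f)\,p(x,\ell;tf)\,\omega(tf^x+sZ^x+\ell K_x)\big]=p_S(\ell)\,\mathbb E\big[(\omega\,P_t\Psi)(f^x+\ell K_x)\big].\tag{16}$$
Indeed, $f^x$ and $V(f)$ are independent, and each of the pairs $(f^x,tf^x+sZ^x)$ and $(V(f),tV(f)+sV(Z))$ is exchangeable.

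*Proof of* (A1). For a face $S$ and $z\in\mathbb Z^d$, let $A=\int_{S\cap Q_z}\lambda(x,\ell;tf)\,dx$. Taking $\Psi=1$ in (16) gives $\mathbb E[A]\le C$. By (13) and Lemma 6, $A\le Cs^{-5/4}M^{1/4}$, where the moments of $M$ are bounded uniformly in $z$ and $S$. Hölder's inequality yields
$$\mathbb E[A^2]\le\mathbb E[A]^{4/5}\,\mathbb E[A^6]^{1/5}\le Cs^{-3/2}\le C(1-t)^{-3/4}.$$
There are $3^d$ faces, and $O(R^d)$ cubes $Q_z$ meet $\Lambda_R$. Hence (A1) holds with $\theta=3/4$.

*Proof of* (A2). Take $t=1/2$. Define $m(x)$ and $m^{(r)}(x)$ in the same way as $m_R(x,\ell;f/2)$ on the open face of dimension $d$, but with the weights $\sigma_{\mathbb R^d}$ and $\sigma_{x+\Lambda_r}$, respectively. These are stationary fields, dominated by $\lambda(x,\ell;f/2)\in L^2$. By (T3), $m^{(r)}(0)\to m(0)$ in $L^2$ as $r\to\infty$. Also by (T3), whenever $x+\Lambda_r\subset\Lambda_R$,
$$m^{(r)}(x)\le m_R(x,\ell;f/2)\le m(x).$$
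Only $O(rR^{d-1})$ cubes $Q_z$ lie within distance $r+1$ of $\partial\Lambda_R$, and each contributes $O(1)$. Therefore
$$\limsup_{R\to\infty}R^{-d}\,\mathbb E\|\nu_{1/2,R}-m\mathbf 1_{\Lambda_R}dx\|_*^2\le C\,\mathbb E\big[(m(0)-m^{(r)}(0))^2\big],$$
where this last $dx$ is the Lebesgue measure on $\mathbb R^d$. Letting $r\to\infty$ proves (A2).

Finally, let $p(\ell)$ be the density of $(f(0),\nabla f(0))$ at $(\ell,0)$, and put $f_\ell=f^0+\ell K$. Define a finite signed measure $\mu$ on $C^\infty(\mathbb R^d)$ by
$$\mu(\Psi)=p(\ell)\,\mathbb E\big[\Psi(f_\ell)\,\sigma_{\mathbb R^d}(0,f_\ell)\,|\det\nabla^2f_\ell(0)|\big].$$
By (16),
$$\mathbb E[m(0)\Psi(f)]=\mu(P_{1/2}\Psi),\qquad a_k(\ell)=\mu(1).\tag{17}$$
To obtain (5), use (15) with $g=0$ and $s=1$. By (T3), $m_R(x,u;0)\to a_k(u)$ as the distance from $x$ to $\partial\Lambda_R$ tends to infinity. Dominated convergence, based on (13), concludes the proof. □

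**3. Examples and applications.** Let $N_R(\ell)$ be the number of connected components of $\Lambda_R\setminus\{f=\ell\}$, so that $N_R(0)$ is the number of nodal domains. Almost surely, $N_R(\ell)$ is the sum of $B_{0,R}(\ell)$ and of the same quantity for $-f$ at level $-\ell$. It is therefore admissible. Formula (17) holds for it with the weight $\sigma_{\mathbb R^d}(0,g)-\sigma_{\mathbb R^d}(0,-g)$, where $k=0$, and its constant is $a=a_0(\ell)-a_0(-\ell)$.

In this section, $F_R$ denotes either $N_R(\ell)$ or one of the $B_{k,R}(\ell)$, $0\le k\le d-1$, and $a$ denotes the corresponding constant.

3.1. *Monochromatic random waves.* Let $\rho$ be the uniform probability on the unit sphere, so that $\Delta f=-f$. Put
$$\tau_d^2=\frac{2^{d-1}\Gamma(d/2)^2}{\pi}\int_{\Lambda_1}\int_{\Lambda_1}|x-y|^{1-d}\,dx\,dy.$$

THEOREM 7. *For every $\ell\in\mathbb R$, as $R\to\infty$,*
$$F_R-\mathbb EF_R=\frac{\ell a}2\int_{\Lambda_R}(f(x)^2-1)\,dx+o(R^{(d+1)/2})\quad\text{in }L^2.\tag{18}$$
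*Moreover,*
$$\frac{\operatorname{Var}(F_R)}{R^{d+1}}\longrightarrow\frac{\ell^2a^2\tau_d^2}4,\qquad\frac{F_R-\mathbb EF_R}{R^{(d+1)/2}}\ \xrightarrow{\ \mathrm{Law}\ }\ N\Big(0,\frac{\ell^2a^2\tau_d^2}4\Big).$$

PROOF. We first check (ND). A linear relation between the values and gradients at $0$ and $y\neq0$ gives $L_1(\xi)+L_2(\xi)e^{iy\cdot\xi}=0$ on the sphere, with $L_1$ and $L_2$ affine. Parametrize a great circle through $y/|y|$ by $\zeta=e^{i\vartheta}$. Then $L_1$ and $L_2$ are rational in $\zeta$, whereas $e^{iy\cdot\xi}=e^{i|y|(\zeta+1/\zeta)/2}$ is not. So $L_1$ and $L_2$ vanish on every such circle, and hence identically.

We have $cR\le w(R)\le CR$. Also, $\rho*\rho$ is absolutely continuous, because $(\xi,\eta)\mapsto\xi+\eta$ is a submersion on the product of spheres outside $\{\xi=\pm\eta\}$. Thus (4) applies. By the divergence theorem,
$$\int_{\Lambda_R}f\,dx=-\int_{\partial\Lambda_R}\partial_nf.$$
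Applying (6) on each face shows that this variable has variance $O(R^d)$, which is negligible.

The functional $m(0)$ is invariant under rotations, and so the kernel $\phi_1$ is constant on the sphere. This means that $m_1=bf$ for a constant $b$. Since $\mu$ is carried by the functions $g$ with $g(0)=\ell$, formula (17) gives
$$b=2\,\mathbb E[m(0)f(0)]=\int g(0)\,\mu(dg)=\ell a.$$
This proves (18).

The integral in (18) equals $I_2(\Psi_R)$, with $\Psi_R=\int_{\Lambda_R}e_x\otimes e_x\,dx$. The usual asymptotics of Bessel functions give
$$K(x)^2=\frac{2^{d-1}\Gamma(d/2)^2}{\pi|x|^{d-1}}\cos^2\Big(|x|-\frac{(d-1)\pi}4\Big)+O(|x|^{-d}).$$
By the Riemann–Lebesgue lemma, the variance $2\iint K(x-y)^2\,dx\,dy$ of $I_2(\Psi_R)$ is asymptotic to $\tau_d^2R^{d+1}$. By (7) and Lemma 4, the contraction of $R^{-(d+1)/2}\Psi_R$ has norm $O(R^{(1-d)/2})$. The theorem of Nualart and Peccati (2005) yields the CLT. □

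The next result exhibits levels at which the limit is nondegenerate.

PROPOSITION 8. *There exists $\ell_d>0$, with $\ell_2=1$, such that $a_0(\ell)>0$ for $\ell>\ell_d$ and $a_0(\ell)<0$ for $\ell<0$. Consequently, the limit in Theorem 7 is nondegenerate for $B_{0,R}(\ell)$ when $\ell<0$ or $\ell>\ell_d$, and for $N_R(\ell)$ when $|\ell|>\ell_d$.*

PROOF. Let $A=\nabla^2f_\ell(0)=\ell\nabla^2K(0)+\nabla^2f^0(0)$. By (T3) and (17),
$$a_0(\ell)\ge p(\ell)\,\mathbb E\big[|\det A|\,(\mathbf 1_{\iota=0}-\mathbf 1_{\iota=1})\big].$$
Since $\nabla^2K(0)$ is negative definite, the last expectation is asymptotic to $\ell^d|\det\nabla^2K(0)|$ as $\ell\to\infty$. If $d=2$ and $\ell>0$, then $\iota\neq2$, because $\operatorname{tr}A=-\ell$. The expectation then equals $\mathbb E[\det A]=(\ell^2-1)/4$. This proves the first assertion.

Let now $\ell<0$. Then $\operatorname{tr}A>0$, so that $\iota\ge1$ and $\sigma_{\mathbb R^d}(0,f_\ell)\le0$. We must show that this weight equals $-1$ with positive probability.

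The radial function $K$ lies in the support of the law of $f$. It is positive at the origin, negative on some sphere, and positive on the boundary of a larger closed ball $O$. Hence the support contains a function $g$ with the same three properties, whose critical points in $O$ are nondegenerate and have distinct values.

Let $u$ be the highest level at which the origin is joined to $\partial O$ in $\{g\ge u\}$. Then $u<0$. Two components merge at this level, at an interior critical point $x$ with $\iota=1$ which is not positive in $O$. As $g>u$ on the connected set $\partial O$, any path leaving $O$ can be rerouted along $\partial O$. So $x$ is not positive in $\mathbb R^d$ either. As in (T1), these properties persist under perturbations that are small in $C^2(O)$.

The support of the law of $f$ is a translation invariant vector space, so it contains $(\ell/u)g(x+\cdot)$. This function is fixed by the continuous map $h\mapsto h^0+\ell K$. It therefore lies in the support of the law of $f_\ell$, which gives the conclusion. □

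REMARK 2. By (18), any two of these statistics with $\ell a\neq0$ are asymptotically proportional after centering, whatever their levels and degrees. At $\ell=0$, Theorem 7 shows that the number of nodal domains has variance $o(R^{d+1})$.

REMARK 3. Several of the papers quoted in the Introduction discard the components that meet $\partial\Lambda_R$. When $d=2$, the number of such components is at most one plus the number of zeros of $f-\ell$ on $\partial\Lambda_R$, which is $O(R)$ in $L^2$. Theorem 7 thus holds in the plane with either convention.

3.2. *Fields with a spectral density.* If $\rho$ has a density $\gamma$, then (ND) holds, because an exponential polynomial vanishing on a set of positive measure is identically zero.

THEOREM 9. *Suppose that $\gamma$ satisfies the assumptions of Theorem* 1(ii) *and is positive on some ball. Then, for every $\ell\in\mathbb R$, there exists $v>0$ such that*
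$$\frac{\operatorname{Var}(F_R)}{|\Lambda_R|}\longrightarrow v^2,\qquad\frac{F_R-\mathbb EF_R}{|\Lambda_R|^{1/2}}\ \xrightarrow{\ \mathrm{Law}\ }\ N(0,v^2).$$

PROOF. By Theorems 1 and 2, only the positivity of $v$ remains to be proved. Let $\sigma$ denote the weight appearing in the definition of $\mu$.

We claim that $\mu(\sigma=1)>0$. The law of $f$ has full support in $C^\infty(\mathbb R^d)$, since a compactly supported distribution whose Fourier transform vanishes on a ball is zero. It is thus enough to exhibit a smooth function with a nondegenerate critical point at which $\sigma=1$, in a way that is stable under small perturbations. A translation and the addition of a constant then move this point to the origin and its value to $\ell$.

For $N_R(\ell)$ and for $k=0$, a local maximum will do. For $1\le k\le d-1$, write $x=(y,z)\in\mathbb R^{k+1}\times\mathbb R^{d-k-1}$, and take a function equal to
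$$y_1/|y|-(|y|-1)^2-|z|^2$$
near the $k$-sphere $\{|y|=1,z=0\}$. The point of this sphere with $y_1=-1$ is critical, with $\iota=k$. It is positive, because the small sphere in (T3) is homologous to the boundary of the rest of the $k$-sphere. The claim follows.

Suppose that $v=0$, and let $\gamma>0$ on the ball $B$. By (3), $\Sigma_q(B\cup-B)=0$ for every $q\ge1$. Choose a real Schwartz function $h$, positive somewhere, whose Fourier transform is supported in $B\cup-B$. Then $\int hm_q\,dx=0$ for all $q\ge1$, so that $\int hm\,dx$ equals a constant $c_0$ almost surely.

Let $\mu_x$ be the translate of $\mu$ to the point $x$, and put $\bar\mu=\int h(x)\mu_x\,dx$. By (17),
$$\bar\mu(P_{1/2}\Psi)=c_0\,\mathbb E[P_{1/2}\Psi(f)]$$
for every bounded $\Psi$. Taking $\Psi(g)=\exp(i\sum_j\theta_jg(x_j))$, we see that $\bar\mu$ equals $c_0$ times the law of $f$.

Let $\mathcal E$ be the set of functions having a nondegenerate critical point $y$ with value $\ell$, weight 1 and $h(y)>0$. This set is null for the law of $f$. On the other hand, for $|\mu_x|$-almost every function, $x$ is the only critical point with value $\ell$. Hence
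$$\bar\mu(\mathcal E)=\mu(\sigma=1)\int h^+dx>0,$$
a contradiction. □

REMARK 4. Theorem 9 applies to the band-limited waves of Sarnak and Wigman (2019), for which $\gamma$ is constant on $\{\alpha\le|\xi|\le1\}$, $0\le\alpha<1$, and zero elsewhere. Their covariances oscillate and are not integrable. The nodal level, and any level at which percolation is critical, are included.

We conclude with fields having long memory.

PROPOSITION 10. *Let $0<\alpha<d$. Suppose that $c|\xi|^{-\alpha}\le\gamma(\xi)\le C|\xi|^{-\alpha}$ for $|\xi|\le1$, and that $\gamma(\xi)\le C|\xi|^{-d-1}$ for $|\xi|>1$. Then, for every $\ell$,*
$$F_R-\mathbb EF_R=a\int_{\Lambda_R}f\,dx+o(R^{(d+\alpha)/2})\quad\text{in }L^2.$$
*If $a\neq0$, then $\operatorname{Var}(F_R)$ is of exact order $R^{d+\alpha}$, and $(F_R-\mathbb EF_R)/\sqrt{\operatorname{Var}(F_R)}$ converges in distribution to $N(0,1)$.*

PROOF. Here $w(R)$ is of exact order $R^\alpha$, so the expansion follows from Theorem 1(iii). The variable $\int_{\Lambda_R}f\,dx$ is Gaussian, with variance $\int|\hat{\mathbf 1}_{\Lambda_R}|^2d\rho$. This variance is at most $CR^{d+\alpha}$ by (6). Restricting the integral to $|\xi|\le1/R$ shows that it is at least $cR^{d+\alpha}$. □
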